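\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\Large Stable Solutions of the Ginzburg--Landau Equation\\[3pt]
in Simply Connected Domains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the 2D Ginzburg--Landau equation
$$-\Delta u=\ve^{-2}(1-|u|^2)u$$
with the homogeneous Neumann condition in a smooth bounded simply connected domain. We prove that for small $\ve$ every stable solution is constant. Nothing is assumed about the number of vortices or about the energy, which a priori may be of order $\ve^{-2}$. The conclusion was known for convex domains and for solutions of energy $O(|\log\ve|)$.

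The theorem also holds for domains that are only immersed in the plane. In this class the restriction on $\ve$ cannot be removed: we construct an immersed disc that carries a stable vortex. For semi-stiff boundary conditions we construct a stable vortex in a star-shaped planar domain.

The proof of the main theorem does not locate the vortices. It combines an inequality for the boundary values of stable solutions with the quasiregularity of the limiting stress potential, which we derive from a recent inequality of Liu and Zhao.
\end{abstract}

\section{Introduction and Main Results}

This paper concerns the Ginzburg--Landau (GL) equation
\begin{equation}\label{GL}
-\Delta u=\frac1{\ve^2}(1-|u|^2)u\quad\text{in }\Omega
\end{equation}
for a complex-valued function $u$ on a smooth bounded two-dimensional domain. Its solutions are the critical points of
\begin{equation}\label{E}
E_\ve(u)=\frac12\int_\Omega|\nabla u|^2+\frac1{4\ve^2}\int_\Omega(1-|u|^2)^2 .
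\end{equation}
If $u$ is left free on the boundary, critical points satisfy the Neumann condition
\begin{equation}\label{N}
\partial_\nu u=0\quad\text{on }\partial\Omega .
\end{equation}
A solution of (\ref{GL}), (\ref{N}) is called \emph{stable} if
\begin{equation}\label{Q}
Q(v):=\int_\Omega|\nabla v|^2-\frac1{\ve^2}(1-|u|^2)|v|^2+\frac2{\ve^2}(u\cdot v)^2\ \ge0
\quad\text{for all }v\in H^1(\Omega;\mathbb C).
\end{equation}
Every local minimizer is stable. Nonconstant stable solutions model currents that persist without an applied field, and the basic question is which domains support them.

We recall what is known. In a convex domain all stable solutions are constant, for every $\ve$. This was proved by Jimbo and Morita \cite{JM1}, following the scalar results \cite{CH,Ma}. In a multiply connected domain there are nonconstant stable solutions without zeros when $\ve$ is small \cite{JMZ,RS}. In dimension three and higher, some contractible domains carry stable solutions with zeros \cite{Da,JM2}. These works left open the case of a nonconvex simply connected planar domain, where a nonconstant solution must have a zero.

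The main result on this case is due to Serfaty \cite{S}: nonconstant solutions satisfying
\begin{equation}\label{log}
E_\ve(u)\le C|\log\ve|
\end{equation}
are unstable for small $\ve$ (see \cite{Ch} for surfaces). Hypothesis (\ref{log}) is sometimes omitted when this result is quoted, for instance in \cite{BR}, but the method depends on it. It bounds the number of vortices, and so reduces the problem to the renormalized energy of \cite{BBH}. For a diverging number of vortices, Rodiac \cite{R2} obtained necessary conditions for stability in the mean field regime, again under assumptions on the energy.

The bound (\ref{log}) is far from automatic. A solution satisfies $E_\ve(u)=\frac1{4\ve^2}\int(1-|u|^4)$, so its energy and its number of vortices may be of order $\ve^{-2}$. Nor does (\ref{log}) follow from stability by a local argument, because the plane waves $\sqrt{1-k^2}\,e^{ikx_1/\ve}$ with $k^2\le1/3$ are stable under compactly supported perturbations.

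Berlyand and Rybalko \cite{BR} asked whether vortices are stabilized by the \emph{semi-stiff} conditions
\begin{equation}\label{SS}
|u|=1,\qquad u\times\partial_\nu u=0\quad\text{on }\partial\Omega,
\end{equation}
which describe critical points in $\JJ=\{u\in H^1:\ |u|=1\text{ on }\partial\Omega\}$. In annular domains they found local minimizers with vortices near the boundary. Dos Santos \cite{DS} extended this to domains with several holes. In simply connected domains, critical points with vortices were obtained by minimax and perturbation methods \cite{BMRS,LM,R1}. We know of no earlier example of a nonconstant local minimizer there.

It is natural to state our results for a slightly larger class of domains. Let $\DD$ be the unit disc. Let $F$ be holomorphic in $\DD$ and smooth in $\overline\DD$, with $F'\ne0$ in $\overline\DD$. We call $\DD$ with the metric $|F'|^2|d\zeta|^2$ a \emph{flat disc}, and denote it by $\Omega$. The function $z=x_1+ix_2=F(\zeta)$ is a Euclidean coordinate near every point, so (\ref{GL})--(\ref{Q}) keep their meaning. The smooth bounded simply connected planar domains are exactly the flat discs with $F$ injective on $\overline\DD$.

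\begin{thm}[Nonexistence of stable vortices]\label{main}
Let $\Omega$ be a smooth bounded simply connected planar domain or, more generally, a flat disc. There is $\ve_0(\Omega)>0$ such that for $\ve<\ve_0$ every stable solution of (\ref{GL}), (\ref{N}) is a constant of modulus one.
\end{thm}

Since Theorem \ref{main} covers all solutions, it has a consequence for all values of $\ve$ at once.

\begin{cor}\label{open}
The flat discs that carry no nonconstant stable solution of (\ref{GL}), (\ref{N}) for any $\ve>0$ form an open set with respect to $C^\infty(\overline\DD)$ convergence of $F$. In particular, this set contains a neighborhood of every smooth convex domain.
\end{cor}

Not every flat disc belongs to this set. Below, a map \emph{has a vortex} if it has nonzero degree on a closed curve in $\Omega$ on which it does not vanish.

\begin{thm}[A stable vortex for the Neumann problem]\label{neu}
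There are a flat disc $\Omega$ and $\ve>0$ such that $E_\ve$ has a local minimizer in $H^1(\Omega;\mathbb C)$ with a vortex.
\end{thm}

\begin{thm}[A stable vortex for the semi-stiff problem]\label{semi}
There is a smooth bounded star-shaped planar domain such that, for all large $\ve$, $E_\ve$ has a local minimizer in $\JJ$ with a vortex.
\end{thm}

We do not decide whether a \emph{planar} simply connected domain can carry a stable Neumann vortex for an intermediate value of $\ve$. By Theorem \ref{neu}, any proof that it cannot must use the injectivity of $F$.

Theorem \ref{main} rests on two results. The first says that a nonconstant stable solution must have the largest possible order of energy on the boundary.

\begin{thm}[Energy gap on the boundary]\label{gap}
There is $\delta(\Omega)>0$ such that every nonconstant stable solution of (\ref{GL}), (\ref{N}) with $\ve<\delta$ satisfies
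$\int_{\partial\Omega}|\nabla u|^2\ge\delta\ve^{-2}$.
\end{thm}

The second describes stable solutions at that order. Set
\begin{equation}\label{Hopf}
\HH=\ve^2\bigl(|\partial_1u|^2-|\partial_2u|^2-2i\,\partial_1u\cdot\partial_2u\bigr).
\end{equation}
Since the stress tensor is divergence free, there is a function $g_\ve:\overline\Omega\to\mathbb C$, the \emph{stress potential}, with
\begin{equation}\label{g}
\partial_zg_\ve=\HH,\qquad\partial_{\bar z}g_\ve=\tfrac12(1-|u|^2)^2 .
\end{equation}

\begin{thm}[Quasiregularity of the limit]\label{qr}
There is an absolute constant $\theta<1$ with the following property. If the stress potentials of a sequence of stable solutions with $\ve\to0$ converge uniformly to $g$, then $|\partial_{\bar z}g|\le\theta|\partial_zg|$ a.e.
\end{thm}

The proof of Theorem \ref{qr} uses the preprint \cite{LZ} of Liu and Zhao. They show that a stable entire solution with $|u|\to1$ at infinity is a constant or a radial vortex of degree $\pm1$. Our blow-up limits need not satisfy this condition at infinity. We therefore use the pointwise inequality behind their theorem (Proposition \ref{LZ}), whose verification in \cite{LZ} is computer-assisted. Theorems \ref{neu}--\ref{gap} are independent of \cite{LZ}. So is the conclusion of Theorem \ref{main} for solutions with $E_\ve(u)\le c(\Omega)\ve^{-2}$ (Remark \ref{indep}).

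The scheme of the proof is as follows. Section \ref{s3} shows that stable solutions have no zeros near the boundary, in contrast with the semi-stiff case. In Section \ref{s4} we test (\ref{Q}) with $\partial_ku+i\psi_ku$. The functions $\partial_ku$ are those of \cite{JM1}, and they produce a curvature term of the wrong sign on the concave part of the boundary. Suitable harmonic phases $\psi_k$ cancel this term up to an error that involves only the variation of $|u|$ on the boundary. This gives Theorem \ref{gap}. Theorem \ref{qr} is proved in Section \ref{s5}. In Section \ref{s6} we note that $g$ has the wrong rotation along $\partial\Omega$ for a quasiregular map of a disc. Hence $g$ is constant, which contradicts Theorem \ref{gap}. The examples are constructed in Section \ref{s7}.

\section{Preliminaries}

Our notation is the following.
\begin{itemize}
\item For $a,b\in\mathbb C$ we write $a\cdot b=\operatorname{Re}(\bar ab)$ and $a\times b=\operatorname{Im}(\bar ab)=(ia)\cdot b$.
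\item $\Gamma=\partial\Omega$ has counterclockwise arclength $s$, outer normal $\nu$, tangent $\tau=i\nu$ and curvature $\kappa$. Thus $\nu_s=\kappa\tau$ and $\nu=\zeta F'/|F'|$.
\item $m=1-|u|^2$, and $Lv=-\Delta v-\ve^{-2}mv+2\ve^{-2}(u\cdot v)u$ is the linearized operator.
\item $Q(\cdot,\cdot)$ is the bilinear form of (\ref{Q}). It satisfies the Cauchy--Schwarz inequality when $u$ is stable.
\item Constants $C$ and $c$ do not depend on $u$ or $\ve$.
\end{itemize}

\subsection{Properties of solutions}

Solutions of (\ref{GL}), (\ref{N}) are smooth in $\overline\Omega$. They satisfy $L(\partial_ku)=L(iu)=0$ and
\begin{equation}\label{meq}
-\ve^2\Delta m+2|u|^2m=2\ve^2|\nabla u|^2 .
\end{equation}
By the maximum principle $|u|\le1$, and $|u|<1$ in $\Omega$ unless $u$ is constant. The solution $u=0$ is unstable. Elliptic estimates at scale $\ve\le1$ give
\begin{equation}\label{Ck}
|D^ku|\le C_k\ve^{-k}\quad\text{in }\overline\Omega .
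\end{equation}
For real $\eta$, testing (\ref{GL}) with $\eta^2u$ gives
\begin{equation}\label{Qeta}
Q(i\eta u)=\int_\Omega|u|^2|\nabla\eta|^2,\qquad
Q(\eta u)=\int_\Omega|u|^2|\nabla\eta|^2+2\ve^{-2}|u|^4\eta^2 .
\end{equation}

\begin{lem}\label{harnack}
Let $u$ solve (\ref{GL}) with $\ve=1$ in $B_4(x_0)$, and let $|u|\le1$. Then, with an absolute constant,
$$|\nabla u|^2+|D^2u|^2+|\nabla m|+|D^2m|\le Cm\quad\text{at }x_0 .$$
\end{lem}

\begin{proof}
By (\ref{meq}), $-\Delta m+2m\ge2|\nabla u|^2$. Green's formula for $-\Delta+2$ in the discs $B_t=B_t(x_0)$, $t\le3$, gives $\int_{B_2}(m+|\nabla u|^2)\le Cm(x_0)$. The coefficients of $L$ are bounded with all derivatives in $B_3$, and $L(\partial_ku)=0$. Hence $\|\nabla u\|_{C^1(B_1)}^2\le Cm(x_0)$. It remains to apply interior estimates to (\ref{meq}), regarded as a linear equation for $m$.
\end{proof}

\subsection{The stress potential}

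Since $\HH=4\ve^2\partial_zu\,\partial_z\bar u$, equation (\ref{GL}) gives $\partial_{\bar z}\HH=\partial_z(m^2/2)$. As $\Omega$ is simply connected, (\ref{g}) defines $g_\ve$ up to a constant. By (\ref{Ck}) its Lipschitz constant is bounded independently of $\ve\le1$. Its Jacobian is
\begin{equation}\label{jac}
\det Dg_\ve=|\HH|^2-\tfrac14m^4 .
\end{equation}
By (\ref{N}) we have $\HH=\ve^2|u_s|^2\bar\tau^2$ on $\Gamma$, so that
\begin{equation}\label{gs}
\tau\,\partial_sg_\ve=\ve^2|u_s|^2+\tfrac12m^2\quad\text{on }\Gamma .
\end{equation}

\section{Absence of near-boundary vortices}\label{s3}

The results of this section do not use simple connectivity. The first lemma is a logarithmic cutoff argument of the kind used for scalar equations in \cite{BCN}.

\begin{lem}\label{jacobi}
Let $O$ be the plane or a half-plane. Let $v$ be a bounded solution of (\ref{GL}) with $\ve=1$, smooth in $\overline O$, whose form $Q$ is nonnegative on compactly supported Lipschitz functions on $\overline O$. Let $\Pi\subset O$ be a half-plane and let $X$ be smooth and bounded in $\overline\Pi$. If $LX=0$ in $\Pi$ and $X=0$ on $\partial\Pi$, then $X=0$.
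\end{lem}

\begin{proof}
Extend $X$ by zero. Take compactly supported cutoffs with $\chi_n=1$ on $B_n$ and $\int|\nabla\chi_n|^2\to0$. Then $Q(\chi_nX)=\int|\nabla\chi_n|^2|X|^2\to0$. For a fixed test function $V$ and large $n$,
$$Q(\chi_nX,V)=\int_{\partial\Pi}\partial_\nu X\cdot V .$$
By the Cauchy--Schwarz inequality this integral vanishes, so $\partial_\nu X=0$ on $\partial\Pi$. Thus $X\in H^2_{\rm loc}(\mathbb R^2)$ and $|\Delta X|\le C|X|$. Since $X$ vanishes on an open set, unique continuation gives $X=0$.
\end{proof}

\begin{lem}\label{layer}
Given $a\ge0$, for small $\ve$ every stable solution of (\ref{GL}), (\ref{N}) satisfies $|u|^2\ge2/5$ within distance $a\ve$ of $\Gamma$.
\end{lem}

\begin{proof}
Take a sequence of stable solutions with $\ve\to0$, and dilate by $1/\ve$ about arbitrary boundary points. By (\ref{Ck}), after rotations a subsequence converges locally smoothly up to the boundary to a solution $v$ in $\{x_2>0\}$. The limit has bounded derivatives, satisfies $\partial_2v=0$ on $\{x_2=0\}$, and is stable in the sense of Lemma \ref{jacobi}. It suffices to prove that $n:=|v|^2\ge1/2$.

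Lemma \ref{jacobi} with $X=\partial_2v$ shows that $v=v(x_1)$. By translation invariance in $x_2$, $v$ is stable in the whole plane. We claim that $n$ is constant.

Suppose first that $n'(t)=0$ for some $t$. Then $v'(t)$ and $iv(t)$ are linearly dependent over $\mathbb R$. A nontrivial combination $\alpha v'+\beta iv$ therefore vanishes on $\{x_1=t\}$, and by Lemma \ref{jacobi} it vanishes everywhere. Hence $n$ is constant.

Otherwise $n$ is strictly monotone. The quantities $c_1=|v'|^2-\frac12(1-n)^2$ and $c_2=v\times v'$ are constant, so
$$(n')^2=P(n):=4n\bigl(c_1+\tfrac12(1-n)^2\bigr)-4c_2^2,\qquad n''=\tfrac12P'(n).$$
The limits $n(\pm\infty)$ are then two distinct double roots of the cubic $P$, which is impossible. This proves the claim.

Finally, for real compactly supported $\chi$,
$$0\le Q(\chi)+Q(i\chi)=\int2|\nabla\chi|^2+(4n-2)\chi^2 .$$
Dilating $\chi$ gives $n\ge1/2$.
\end{proof}

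\section{A lower bound for the energy on the boundary}\label{s4}

Let $j=u\times u_s$ be the current along $\Gamma$. Let $G=G_1+iG_2$ be the harmonic function in $\Omega$ with $G=j\nu$ on $\Gamma$.

\subsection{An inequality valid for all $\ve$}

\begin{prop}\label{bdry}
Every stable solution of (\ref{GL}), (\ref{N}) satisfies
\begin{equation}\label{b1}
\int_\Omega|\nabla G|^2\le-\int_\Gamma\kappa|u_s|^2,\qquad
4\int_\Omega|\partial_zG|^2\le-\int_\Gamma\kappa\,(|u_s|^2-j^2).
\end{equation}
Consequently, with $C=C(\Omega)$,
\begin{equation}\label{b2}
\|j\|_{L^4(\Gamma)}^2\le C\int_\Gamma|u_s|^2,\qquad
\int_\Gamma|u_s|^2\le C\int_\Gamma(|u_s|^2-j^2).
\end{equation}
\end{prop}

\begin{proof}
Differentiating (\ref{N}) along $\Gamma$ gives $D^2u(\nu,\tau)=-\kappa u_s$. Also $D^2u(\tau,\tau)=u_{ss}$, so
\begin{equation}\label{R}
R:=D^2u(\nu,\nu)=-u_{ss}-\ve^{-2}mu\quad\text{on }\Gamma .
\end{equation}
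Since $L(\partial_ku)=0$, for every $V\in H^1$ we have
\begin{equation}\label{green}
Q(\partial_ku,V)=\int_\Gamma(R\nu_k-\kappa u_s\tau_k)\cdot V .
\end{equation}
As $\partial_ku=u_s\tau_k$ on $\Gamma$, it follows that
\begin{equation}\label{trace}
\sum_{k=1,2}Q(\partial_ku)=-\int_\Gamma\kappa|u_s|^2 .
\end{equation}

Let $\psi_k$ be real and such that $\psi_k+iG_k$ is holomorphic. Then $|\nabla\psi_k|=|\nabla G_k|$, and on $\Gamma$
$$\partial_\nu\psi_k=\partial_sG_k=j_s\nu_k+\kappa j\tau_k .$$
By (\ref{R}), $R\cdot iu=-j_s$. Thus (\ref{green}) gives
$$Q(\partial_ku,i\psi_ku)=-\int_\Gamma\psi_k\,\partial_\nu\psi_k=-\int_\Omega|\nabla G_k|^2 .$$
By (\ref{Qeta}), $Q(i\psi_ku)\le\int|\nabla G_k|^2$. Hence $\sum_kQ(\partial_ku+i\psi_ku)\ge0$ implies the first inequality in (\ref{b1}).

Every smooth function $W$ with $W=b\nu$ on $\Gamma$, $b$ real, satisfies
\begin{equation}\label{gaffney}
4\int_\Omega|\partial_zW|^2-\int_\Omega|\nabla W|^2=2\int_\Omega\det DW=\int_\Gamma W\times W_s=\int_\Gamma\kappa b^2 .
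\end{equation}
With $W=G$ this gives the second inequality in (\ref{b1}).

The first bound in (\ref{b2}) follows from (\ref{b1}), from $|G|=|j|\le|u_s|$ on $\Gamma$, and from the trace embedding of $H^1(\Omega)$ in $L^4(\Gamma)$.

For the second, apply (\ref{gaffney}) in the standard unit disc to $W=\overline{F'}\,G$. Here $W=j|F'|\zeta$ on $\partial\DD$, $\partial_\zeta W=|F'|^2\partial_zG$, and the curvature is $1$. Therefore $\int_\Gamma j^2\le C\int_\Omega|\partial_zG|^2$. Now use (\ref{b1}) and $|u_s|^2-j^2\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}

Let $\ve$ be small, and put
$$N=\int_\Gamma|u_s|^2,\qquad M=\int_\Gamma m_s^2+\ve^{-2}m^2 .$$
On $\Gamma$ we have $|u|^2|u_s|^2=j^2+\frac14m_s^2$, and $|u|^2\ge2/5$ by Lemma \ref{layer}. Hence
\begin{equation}\label{split}
|u_s|^2-j^2=m|u_s|^2+\tfrac14m_s^2,\qquad m|u_s|^2\le\tfrac52mj^2+\tfrac38m_s^2 .
\end{equation}
By (\ref{b2}),
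\begin{equation}\label{mj}
\int_\Gamma mj^2\le C\ve M^{1/2}N .
\end{equation}
By (\ref{R}), $u\cdot R=\frac12m_{ss}+|u_s|^2-\ve^{-2}|u|^2m$. Multiplying by $m$ and integrating over $\Gamma$, we obtain
\begin{equation}\label{amp}
\int_\Gamma\tfrac12m_s^2+\ve^{-2}|u|^2m^2=\int_\Gamma m|u_s|^2-\int_\Gamma m\,u\cdot R .
\end{equation}

To estimate the last term, use normal coordinates $(s,d)$ near $\Gamma$, where $d$ is the distance to $\Gamma$. Set $\eta_k=m(s,0)\nu_k(s)(1-d/\ve)_+$. Formula (\ref{green}) gives
$$\sum_kQ(\partial_ku,\eta_ku)=\int_\Gamma m\,u\cdot R .$$
By (\ref{Qeta}), $\sum_kQ(\eta_ku)\le C\ve M$. By (\ref{trace}), $\sum_kQ(\partial_ku)\le CN$. The Cauchy--Schwarz inequality for $Q$ therefore bounds the last term of (\ref{amp}) by $C(\ve MN)^{1/2}$.

Now (\ref{split})--(\ref{amp}) yield $\frac18M\le C\ve M^{1/2}N+C(\ve MN)^{1/2}$, that is,
\begin{equation}\label{M}
M\le C(\ve^2N+\ve)N .
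\end{equation}
Using the second bound in (\ref{b2}), and then (\ref{split}), (\ref{mj}) and (\ref{M}), we find
$$N\le C(M+\ve M^{1/2}N)\le C(\ve^2N+\ve)N .$$
If $\ve$ and $\ve^2N$ are both smaller than a suitable $\delta$, then $N=0$, and so $M=0$. In that case $g_\ve$ is constant on $\Gamma$ by (\ref{gs}), and
$$\int_\Omega\tfrac12m^2=\int_\Omega\partial_{\bar z}g_\ve=\frac1{2i}\int_\Gamma g_\ve\,dz=0 .$$
Thus $m=0$, and $u$ is constant by (\ref{meq}).\qed

\section{Asymptotic behavior of the stress potential}\label{s5}

\subsection{The inequality of Liu and Zhao}

In this subsection $\ve=1$. Let $U(x)=f(|x|)x/|x|$ be the radial vortex of degree one:
\begin{equation}\label{f}
f''+\frac{f'}r-\frac f{r^2}+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1 .
\end{equation}
It is a diffeomorphism of the plane onto $\DD$. As $r\to\infty$ one has $1-f^2\sim r^{-2}$, $f'\sim r^{-3}$ and $f''=O(r^{-4})$; see \cite{HH} and \cite[\S2]{LZ}.

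Let $u\not\equiv0$ be a solution with $|u|<1$ in a connected open set. It is analytic, so its zeros form a null set. Following \cite{LZ}, put
$$w=U^{-1}\circ u=re^{i\phi},\qquad\xi_k=(\partial_kU)(w),$$
so that $u=f(r)e^{i\phi}$. Away from the zeros define
$$p=\nabla\phi,\quad A=|\nabla r|^2,\quad B=r^2|p|^2,\quad
\mathcal D=\frac{(A-1)^2}{(1+r^2)^3}+\frac{(B-1)^2}{1+r^2}.$$

\begin{prop}[{\cite[\S\S3--4 and Lemma 4.1]{LZ}}]\label{LZ}
There is a locally Lipschitz vector field $Z$ such that a.e.
\begin{gather}
\sum_{k=1,2}\xi_k\cdot L\xi_k+10^{-3}\,\mathcal D\le|\HH|^2-\tfrac14m^4+\dv Z,\label{LZ1}\\
|Z|\le C\,\frac{|Dw|\,|D^2w|}{(1+r)^2}+C\,\frac{|Dw|+|Dw|^3}{(1+r)^3}.\label{LZ2}
\end{gather}
\end{prop}

In \cite{LZ} this is written after integration over the plane. Appendix B records the divergences that are discarded there.

We need two more facts. The equation $\Delta|u|=|u|(|p|^2-m)$ and (\ref{f}) give
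$$\Delta r=\frac1r-\frac{f''}{f'}(A-1)+\frac f{r^2f'}(B-1).$$
Consequently
\begin{equation}\label{defect}
|A-1|+|r\Delta r-1|\le C(1+r)^3\mathcal D^{1/2},\qquad|B-1|\le C(1+r)\mathcal D^{1/2}.
\end{equation}
Next, Lemma \ref{harnack} and the relation $m=1-f(r)^2$ show that, at distance at least $4$ from the boundary,
\begin{equation}\label{wb}
|Dw|+|D^2w|\le C(1+r),\qquad r|p|+r|\nabla p|+|\nabla B|\le C\ \text{ where }r\ge1 .
\end{equation}
In particular $Z$, $\mathcal D$, $\xi_k$ and $\nabla\xi_k$ are bounded there by absolute constants.

\subsection{Proof of Theorem \ref{qr}}

We may assume that the solutions are nonconstant. In this proof, derivatives of $u$ and of functions built from it are taken in the variable $x/\ve$, so the preceding formulas apply. Derivatives of $g_\ve$ and $g$ are still taken in $x$.

If an expression $\varphi$ is locally bounded uniformly along the sequence, $\av\varphi$ denotes its weak-$*$ limit in $L^\infty_{\rm loc}(\Omega)$. Only countably many expressions occur, so after passing to a subsequence all these limits exist. Relations between them hold a.e. Let
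$$q(v,v')=\nabla v\cdot\nabla v'-m\,v\cdot v'+2(u\cdot v)(u\cdot v').$$
We use three rules.
\begin{itemize}
\item[a)] The divergence of a locally bounded field tends to zero in distributions, because in the variable $x$ it carries a factor $\ve$.
\item[b)] If $v$ and $\nabla v$ are locally bounded, then $\av{q(v,v)}\ge0$. Indeed, for fixed $\chi\in C_c^\infty(\Omega)$ we have $0\le\ve^2Q(\chi v)=\int\chi^2q(v,v)\,dx+O(\ve)$. Hence $\av{q(\cdot,\cdot)}$ satisfies the Cauchy--Schwarz inequality.
\item[c)] By (\ref{jac}) and the weak continuity of Jacobians,
$$\Lambda:=\av{|\HH|^2-\tfrac14m^4}=|\partial_zg|^2-|\partial_{\bar z}g|^2 .$$
\end{itemize}
Put $\mu=\av{m^2}=2\partial_{\bar z}g$. By c), it suffices to prove that
\begin{equation}\label{goal}
\mu\le C\Lambda^{1/2}.
\end{equation}
Since $q(\xi_k,\xi_k)=\xi_k\cdot L\xi_k+\dv(\xi_k\cdot\nabla\xi_k)$, Proposition \ref{LZ} and rules a), b) give
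\begin{equation}\label{start}
0\le\sum_k\av{q(\xi_k,\xi_k)}\le\Lambda,\qquad\av{\mathcal D}\le10^3\Lambda .
\end{equation}

The difficulty in (\ref{goal}) lies in small values of $\mu$, where the vortices may be far apart and each of them is nearly radial. We measure their density by the flux of $\nabla\log r$ through the level sets of $r$. We show that this flux is almost independent of the level, and that stability makes it small on high levels.

Fix an integer $K\ge1$ such that
\begin{equation}\label{K}
m\le\tfrac12,\qquad f^2/r^2-f'^2\ge\tfrac12m,\qquad rf'/f\le\tfrac14\qquad\text{for }r\ge K .
\end{equation}
Fix a smooth nondecreasing function $h$ with $h=0$ on $[0,1]$ and $h=1$ on $[2,\infty)$. For integers $t\ge K$ set
$$h_t(r)=h(r/t),\qquad\Phi_t=\av{h_t'(r)A/r}.$$
Below, $\lambda\ge2K$ is an integer, and constants do not depend on $\lambda$.

\medskip\noindent{\bf Step 1: $\mu\le C(\Phi_K+\Lambda)$.}
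The quantity $|\HH|$ is the difference of the eigenvalues of the matrix $f'^2\nabla r\otimes\nabla r+f^2p\otimes p$. So for $r\ge K$, by (\ref{defect}) and (\ref{K}),
$$|\HH|\ge f^2B/r^2-f'^2A\ge\tfrac12m-C\mathcal D^{1/2}.$$
Thus $m^2\le8|\HH|^2+C\mathcal D$ and $2m^4\le m^2/2$ for $r\ge K$. It follows that, for all values of $r$,
\begin{equation}\label{s1a}
\tfrac12m^2\le8\bigl(|\HH|^2-\tfrac14m^4\bigr)+C\mathcal D+3(1-h_K).
\end{equation}
Next apply a) to the smooth bounded field $(1-h_K)r\nabla r$. This gives
$$\av{(1-h_K)(A+r\Delta r)}=\av{rh_K'A}\le4K^2\Phi_K .$$
For $r\le2K$ we have $A+r\Delta r\ge2-C\mathcal D^{1/2}\ge1-C\mathcal D$. Hence $\av{1-h_K}\le C(\Phi_K+\Lambda)$. Insert this in the limit of (\ref{s1a}) and use (\ref{start}).

\medskip\noindent{\bf Step 2: $\Phi_K\le2\Phi_\lambda+C\bigl(\lambda^{-2}+\lambda^2\Lambda+(\mu\Lambda)^{1/2}\bigr)$.}
Where $r\ge K$ and $p\ne0$, write locally $p=|p|(\cos\gamma,\sin\gamma)$. Since $p$ is curl free,
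$$Y:=(-\partial_2\gamma,\partial_1\gamma)=\nabla\log|p|-\frac{p\,\dv p}{|p|^2}.$$
This field is divergence free. From $\dv(f^2p)=0$ and $|p|=B^{1/2}/r$ we obtain
$$Y\cdot\nabla r=\frac{\nabla B\cdot\nabla r}{2B}-S,\qquad
S:=\frac Ar-\frac{2f'}f\,\frac{(p\cdot\nabla r)^2}{|p|^2}.$$
By (\ref{K}), $A/(2r)\le S\le A/r$. By (\ref{wb}), $|Y|\le C$ where $B\ge1/4$. Put
$$\chi=h_K(r)-h_\lambda(r),\qquad\vartheta=h(4B),\qquad\Theta=\int_1^B\frac{h(4t)}{2t}\,dt .$$
The field $\chi\vartheta Y-\Theta\nabla\chi$ is smooth and bounded, and its divergence equals
$$\chi\nabla\vartheta\cdot Y-\vartheta(h_K'-h_\lambda')S-\Theta\Delta\chi .$$
The functions $\chi\nabla\vartheta\cdot Y$ and $(1-\vartheta)h_K'A/r$ are bounded by (\ref{wb}). They vanish outside the set $\{B\le1/2,\ r\le2\lambda\}$, and on this set $1\le C\lambda^2\mathcal D$. So a) and (\ref{start}) give
$$\tfrac12\Phi_K\le\Phi_\lambda+C\lambda^2\Lambda+\av{|\Theta\Delta\chi|}.$$
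We have $|\Theta|\le2|B-1|$. The function $\Delta(h_t(r))$ is supported in $\{t\le r\le2t\}$, and there (\ref{defect}) yields
$$|\Theta\,\Delta(h_t(r))|\le Ct\mathcal D^{1/2}\bigl(t^{-2}+t\mathcal D^{1/2}\bigr).$$
For $t=\lambda$ this is at most $C(\lambda^{-4}+\lambda^2\mathcal D)$. For $t=K$ it is at most $C(m\mathcal D^{1/2}+\mathcal D)$. Since $\av{m\mathcal D^{1/2}}\le C(\mu\Lambda)^{1/2}$, the step follows.

\medskip\noindent{\bf Step 3: $\Phi_\lambda\le C(\lambda^{-2}+\lambda^2\Lambda)$.}
Let $(c_1,s_1)=(\cos\phi,\sin\phi)$ and $(c_2,s_2)=(\sin\phi,-\cos\phi)$. Then
$$\xi_k=(\eta_k+i\sigma_k)u,\qquad\eta_k=\frac{f'}fc_k,\quad\sigma_k=-\frac{s_k}r .$$
We pair $\xi_k$ with $v_k=i\psi_ku$, where $\psi_k=\beta(r)s_k$ and $\beta=\lambda h_\lambda$. Since $L(iu)=0$, up to divergences of bounded fields we have $q(v_k,v_k)=f^2|\nabla\psi_k|^2$ and
$$q(\xi_k,v_k)=\nabla\psi_k\cdot\bigl(iu\cdot\nabla\xi_k-\xi_k\cdot\nabla(iu)\bigr)
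=f^2\,\nabla\psi_k\cdot(\nabla\sigma_k+2\eta_kp).$$
Sum over $k$, using $\sum s_k^2=\sum c_k^2=1$ and $\sum s_kc_k=0$. On the support of $\beta$ we have $f^2\ge1/2$ and $|p|\le C/\lambda$. Hence
\begin{align*}
\sum_k\av{q(\xi_k,v_k)}&=\Bigl\langle\frac{f^2\beta'A}{r^2}-\frac{f^2\beta|p|^2}r+2ff'\beta|p|^2\Bigr\rangle\ge\tfrac14\Phi_\lambda-C\lambda^{-2},\\
\sum_k\av{q(v_k,v_k)}&=\av{f^2(\beta'^2A+\beta^2|p|^2)}\le C(\lambda^2\Phi_\lambda+1).
\end{align*}
By b) and (\ref{start}),
$$\tfrac14\Phi_\lambda\le C\lambda^{-2}+C(\lambda^2\Lambda)^{1/2}(\Phi_\lambda+\lambda^{-2})^{1/2},$$
and Young's inequality completes the step.

\medskip\noindent{\bf Final step.}
Combining the three steps and absorbing $(\mu\Lambda)^{1/2}$, we find that a.e.
$$\mu\le C(\lambda^{-2}+\lambda^2\Lambda)\quad\text{for all integers }\lambda\ge2K .$$
At points where $\Lambda=0$, let $\lambda\to\infty$. At the other points take $\lambda=2K+\lceil\Lambda^{-1/4}\rceil$. Since $\Lambda\le C$ by Lemma \ref{harnack}, we obtain (\ref{goal}).\qed

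\section{Proof of Theorem \ref{main}}\label{s6}

A holomorphic quadratic differential on a disc that is real on the boundary must vanish. This fact is familiar from free boundary problems \cite{Ni}. We need a quasiconformal version of it.

\begin{lem}\label{top}
Let $g$ be Lipschitz on the closure of a flat disc $\Omega$. Suppose that $|\partial_{\bar z}g|\le\theta|\partial_zg|$ a.e.\ with $\theta<1$, and that $\tau\,\partial_sg$ is real a.e.\ on $\Gamma$. Then $g$ is constant.
\end{lem}

\begin{proof}
Regard $g$ as a function on $\overline\DD$. By the Sto\"\i low factorization \cite[\S5.5]{AIM}, $g=\varphi\circ\omega$, where $\varphi$ is holomorphic and $\omega$ is an orientation preserving quasiconformal homeomorphism of $\DD$. By Mori's theorem, $\omega$ and $\omega^{-1}$ extend to H\"older homeomorphisms of $\overline\DD$.

Thus $\varphi$ is continuous in $\overline\DD$ and has bounded variation on $\partial\DD$. By the theorem of F.~and M.~Riesz \cite[Ch.~3]{Du}, $\varphi'$ belongs to the Hardy class $H^1$, and $d\varphi=i\zeta\varphi'(\zeta)\,|d\zeta|$ on $\partial\DD$.

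The map $\tau=i\zeta F'/|F'|$ has degree one, because $F'$ has no zeros. Hence $\tau\circ\omega^{-1}=i\zeta e^{i\alpha}$ with $\alpha$ real and H\"older continuous. The measure $(\tau\circ\omega^{-1})\,d\varphi$ is the image of $\tau\,dg$ under $\omega$, so it is real. This means that $\zeta^2e^{i\alpha}\varphi'$ is real a.e.\ on $\partial\DD$.

By Privalov's theorem there is a holomorphic $\Psi$, continuous in $\overline\DD$, with $\operatorname{Im}\Psi=\alpha$ on $\partial\DD$. The function $\zeta^2e^\Psi\varphi'$ is of Hardy class $H^1$ and has real boundary values, so it is constant. It vanishes at the origin. Therefore $\varphi'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there are nonconstant stable solutions along a sequence $\ve\to0$. Normalize their stress potentials to vanish at a fixed point. They are uniformly Lipschitz, so a subsequence converges uniformly on $\overline\Omega$ to a Lipschitz function $g$, and $\partial_sg_\ve\to\partial_sg$ weakly-$*$ in $L^\infty(\Gamma)$. By (\ref{gs}), $\tau\,\partial_sg$ is real. Theorem \ref{qr} and Lemma \ref{top} show that $g$ is constant. Using (\ref{gs}) again,
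$$\ve^2\int_\Gamma|\nabla u|^2\le\int_\Gamma\tau\,\partial_sg_\ve\longrightarrow0 .$$
This contradicts Theorem \ref{gap}.
\end{proof}

\begin{rem}\label{indep}
If $\ve^2E_\ve(u)\to0$, then $Dg_\ve\to0$ in $L^1(\Omega)$, so $g$ is constant without any use of Section \ref{s5}. Hence Theorem \ref{gap} alone gives $c(\Omega)>0$ such that stable solutions with $\ve\le c$ and $E_\ve(u)\le c\,\ve^{-2}$ are constant.
\end{rem}

\begin{proof}[Proof of Corollary \ref{open}]
Let $F_n\to F$ smoothly, and suppose that the flat disc of $F$ carries no nonconstant stable solution. Suppose that $u_n$ is a nonconstant stable solution for $F_n$ with parameter $\ve_n$.

The constants in (\ref{Ck}) and in Section \ref{s4} can be taken independent of $n$. The blow-up limits in Lemma \ref{layer} are still defined on a half-plane. The weak limits in Sections \ref{s5} and \ref{s6} can be taken on $\DD$, where the metrics converge smoothly. So the proof of Theorem \ref{main} applies to this sequence, and $\inf\ve_n>0$.

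Test (\ref{GL}) with $u_n-a_n$, where $a_n$ is the mean of $u_n$. Since $u\mapsto|u|^2u$ is monotone, we get $\int|\nabla u_n|^2\le\ve_n^{-2}\int|u_n-a_n|^2$. By Poincar\'e's inequality, $\sup\ve_n<\infty$.

A subsequence of $u_n$ therefore converges smoothly to a stable solution for $F$, which is a constant of modulus one. For large $n$ we can write $u_n=\rho e^{i\phi}$ with $\rho>0$ and $\phi$ single valued. Then $\dv(\rho^2\nabla\phi)=0$ and $\partial_\nu\phi=0$, so $\phi$ is constant. Integrating (\ref{GL}) gives $\int\rho(1-\rho^2)=0$. Hence $u_n$ is constant, a contradiction. The last assertion follows from \cite{JM1}.
\end{proof}

\section{Local minimizers with a vortex}\label{s7}

As in \cite{BR}, we minimize under a weakly closed constraint and then show that the constraint is inactive. As in \cite{BMRS}, the problem for large $\ve$ is governed by the M\"obius maps $\MM_c(\zeta)=(\zeta+c)/(1+\bar c\zeta)$, $|c|<1$. In the variable $\zeta$,
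$$E_\ve(u)=\frac12\int_\DD|\nabla u|^2+\frac{P(u)}{4\ve^2},\qquad P(u)=\int_\DD|F'|^2(1-|u|^2)^2 .$$

\begin{lem}\label{domain}
Let $F(\zeta)=\zeta(1-\varrho^3\zeta^3)^{-2/3}$. If $\varrho<1$ is close enough to $1$, then $c\mapsto P(\MM_c)$ has a strict local minimum at $c=0$.
\end{lem}

The computation is given in Appendix A. Fix such an $F$. Since
$$\operatorname{Re}\frac{\zeta F'}F=\operatorname{Re}\frac{1+\varrho^3\zeta^3}{1-\varrho^3\zeta^3}>0\quad\text{near }\overline\DD,$$
$F$ maps $\DD$ conformally onto a smooth bounded star-shaped domain.

Choose $0<t\le1/10$ such that $P(\MM_c)>P(\MM_0)$ for $0<|c|^2\le t$. Let $\hat u_n$ be the Fourier coefficients of the trace of $u$ on $\partial\DD$, and put
$$\KK=\{u\in H^1(\DD;\mathbb C):|\hat u_1|\ge1-t\},\qquad
\mathcal S_\ve=\{u\in\JJ\cap\KK:E_\ve(u)\le E_\ve(\MM_0)\}.$$
The sets $\KK$ and $\JJ$ are closed under weak $H^1$ convergence.

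\begin{lem}\label{close}
As $\ve\to\infty$, the $H^1$ distance from $u\in\mathcal S_\ve$ to the set of rotations $\{e^{i\alpha}\zeta:\alpha\in\mathbb R\}$ tends to zero, uniformly in $u$.
\end{lem}

\begin{proof}
For $u\in\JJ\cap\KK$ the degree $d=\sum n|\hat u_n|^2$ is an integer \cite{Br}, and
$$\frac1{2\pi}\int_\DD|\nabla u|^2\ge\sum|n||\hat u_n|^2\ge\max\{d,\ 2(1-t)^2-d\}\ge1 .$$
If equality holds throughout, then $d=1$ and $u$ is holomorphic. Thus $u=e^{i\alpha}\MM_c$, and $|c|^2=1-|\hat u_1|\le t$.

Let $u_\ve\in\mathcal S_\ve$ with $\ve\to\infty$. By the displayed inequality, $P(u_\ve)\le P(\MM_0)$ and $\int|\nabla u_\ve|^2\to2\pi$. Any weak limit lies in $\JJ\cap\KK$ and realizes equality. It is therefore a strong limit, of the form $e^{i\alpha}\MM_c$ with $|c|^2\le t$ and $P(\MM_c)\le P(\MM_0)$. Hence $c=0$.
\end{proof}

By Lemma \ref{close} and interior elliptic estimates, the following holds for all large $\ve$.
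\begin{itemize}
\item[$(*)$] Every $u\in\mathcal S_\ve$ satisfies $|\hat u_1|>1-t$. If $u$ also solves (\ref{GL}), then $|u-e^{i\alpha}\zeta|<1/4$ on $\{|\zeta|=1/2\}$ for some $\alpha$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{semi}]
The minimum of $E_\ve$ over $\JJ\cap\KK$ is attained, and any minimizer belongs to $\mathcal S_\ve$. By $(*)$ it is a local minimizer in $\JJ$. So it solves (\ref{GL}), (\ref{SS}), and it has degree one on $\{|\zeta|=1/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neu}]
Fix $\ve$ for which $(*)$ holds; constants may now depend on it. We add a large area near the boundary, so that the potential term itself forces $|u|$ to be close to $1$ there. For integers $\ell\ge2$ define flat discs by
$$F_\ell'(\zeta)=F'(\zeta)\exp(\ell\zeta^\ell),$$
and let $E^\ell$ be the corresponding energies (\ref{E}). Note that $F_\ell'\to F'$ locally uniformly in $\DD$. Let $u^\ell$ minimize $E^\ell$ over $\KK$.

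For $\sigma<1$ the map $\zeta/\max\{|\zeta|,\sigma\}$ belongs to $\KK$, and its potential term is supported in $\{|\zeta|\le\sigma\}$. Comparing with it, and letting first $\ell\to\infty$ and then $\sigma\to1$, we get
$$\limsup_{\ell\to\infty}E^\ell(u^\ell)\le E_\ve(\MM_0).$$
So a subsequence of $u^\ell$ converges weakly in $H^1$ to some $u\in\KK$. By lower semicontinuity and Fatou's lemma, $E_\ve(u)\le E_\ve(\MM_0)$.

We claim that $u\in\JJ$. Let $I_\ell=\{\zeta\in\partial\DD:\operatorname{Re}\zeta^\ell\ge1/2\}$. On the radial segments of length $1/\ell$ ending at $I_\ell$ we have $\operatorname{Re}\zeta^\ell\ge1/8$, and hence $|F_\ell'|^2\ge ce^{\ell/4}$. The one-dimensional trace inequality on these segments and the energy bound give
$$\int_{I_\ell}(1-|u^\ell|)^2\,|d\zeta|\le C(\ell e^{-\ell/4}+\ell^{-1})\longrightarrow0 .$$
The traces of $u^\ell$ converge strongly in $L^2(\partial\DD)$, and the indicator functions of $I_\ell$ converge weakly-$*$ to $1/3$. This proves the claim.

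Thus $u\in\mathcal S_\ve$. By $(*)$, $|\hat u^\ell_1|>1-t$ for large $\ell$, so $u^\ell$ is a local minimizer of $E^\ell$ in $H^1$. By interior estimates, $u^\ell\to u$ locally uniformly and $u$ solves (\ref{GL}). By $(*)$ again, $u^\ell$ has degree one on $\{|\zeta|=1/2\}$ for large $\ell$.
\end{proof}

\section*{Appendix A}

We prove Lemma \ref{domain}. We have
$$1-|\MM_c|^2=\frac{(1-|c|^2)(1-|\zeta|^2)}{|1+\bar c\zeta|^2}.$$
The weight $|F'|^2$ is invariant under rotation by $2\pi/3$. When we expand in $c$, the terms containing $\bar c\zeta$, $(\bar c\zeta)^2$ and their conjugates therefore integrate to zero. This leaves
$$P(\MM_c)=P(\MM_0)+2|c|^2\int_\DD|F'|^2(1-|\zeta|^2)^2(2|\zeta|^2-1)+O(|c|^3).$$
Write $F=\sum b_n\varrho^{n-1}\zeta^n$ with $n=1,4,7,\dots$ Then $b_1=1$ and $b_{n+3}=\frac{n+1}{n+2}b_n$. The integral equals $2\pi\sum a_n\varrho^{2n-2}$, where
$$a_n=\frac{n(n-3)\,b_n^2}{(n+1)(n+2)(n+3)}.$$
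Here $a_1=-1/12$ and all other terms are positive. So it suffices to show that $\sum_{n\ge4}a_n>1/12$.

The numbers $b_4,\dots,b_{16}$ are $\frac23,\frac59,\frac{40}{81},\frac{110}{243},\frac{308}{729}$. They give
$$a_4>0.008,\quad a_7>0.012,\quad a_{10}>0.009,\quad a_{13}>0.007,\quad a_{16}>0.006 .$$
Since $(n+1)^3(n+3)-n(n+2)^3=2n+3>0$, the sequence $n^{1/3}b_n$ increases. Hence $n^{5/3}a_n$ increases for $n\ge4$, and
$$\sum_{n\ge16}a_n\ge a_{16}\int_0^\infty\Bigl(\frac{16}{16+3x}\Bigr)^{5/3}dx=8a_{16}>0.048 .$$
Thus $\sum_{n\ge4}a_n>0.084>1/12$.

\section*{Appendix B}

We explain how Proposition \ref{LZ} is read off from \cite{LZ}. In this appendix the radial functions $T,H,Y,\tau$, the matrix $\mathcal G$ and the expression $\mathcal S\ge0$ are those of \cite[\S\S3--4]{LZ}. Let $I_1,I_2,I_3$ be the integrands on the right-hand sides of formulas (3.5), (4.5) and (4.6) of that paper. With $\varkappa=9rH/(40+9r^2)$, put
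\begin{align*}
Z^{(1)}_j&=\mathcal G_{\alpha\beta}\,(\partial_iw^\alpha\,\partial_{ij}w^\beta-\partial_jw^\alpha\,\Delta w^\beta),\\
Z^{(2)}&=\tfrac12\bigl[YA+(H'-Y)B+\varkappa(A-B)\bigr]\nabla r-(\tau+\varkappa)\,r^2(p\cdot\nabla r)\,p .
\end{align*}
The computations of \cite[\S3, \S4.1, \S4.2]{LZ} are, respectively, the pointwise identities
\begin{align*}
\textstyle\sum_k\xi_k\cdot L\xi_k-\bigl(|\HH|^2-\tfrac14m^4\bigr)&=I_1+\dv(2rT^2\nabla r),\\
\mathcal S&=I_2+\dv Z^{(1)},\\
I_1+I_2&=I_3-\dv Z^{(2)}+\tfrac12\dv(H'\nabla r).
\end{align*}
They use only the equations for $u$ and $f$. The condition at infinity enters there only to make the integrals converge and to show that $|\HH|^2-\frac14m^4$ and the divergences integrate to zero.

Lemma 4.1 of \cite{LZ}, which is a statement about $f$ alone, gives $I_3\le-10^{-3}\mathcal D$. Adding the three identities, we obtain (\ref{LZ1}) with
$$Z=Z^{(1)}-Z^{(2)}+(2rT^2+\tfrac12H')\nabla r .$$
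By \cite[\S4.1]{LZ} these fields are locally Lipschitz across the zeros of $u$. The expansions given there show that $|\mathcal G|\le C(1+r)^{-2}$, and that $Y$, $H'$, $\tau$, $\varkappa$ and $rT^2$ are $O((1+r)^{-3})$. This gives (\ref{LZ2}).

\end{document}
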